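\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\epsilon}

\title[Failure of energy-capacity inequalities in codimension two]{Coisotropic submanifolds of codimension two and the failure of energy-capacity inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed coisotropic submanifolds of codimension two with zero displacement energy, starting in dimension six. We also show that Usher's rigidity conjecture fails in codimension two in every symplectic manifold of dimension at least six.
\end{abstract}
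\maketitle

\section{Introduction and main results}

In this paper we show that the energy-capacity inequality of Lisi and Rieser \cite{LR25} has no analogue for coisotropic submanifolds of codimension two. They proved that $\hat c_{\mathrm{HZ}}(W,L)\le d(L)$ for a closed monotone Lagrangian $L$ with minimal Maslov number at least $2$, where $d$ denotes displacement energy. Their capacity is a variant of one that is defined in every codimension \cite{LR20} and is always positive. A coisotropic version of the inequality, with any constant, would therefore imply that closed coisotropic submanifolds have positive displacement energy. Ginzburg asked whether they do, and conjectured that the answer is yes \cite[Question 1.1]{Gi}. Usher made the companion conjecture that a closed coisotropic submanifold of a geometrically bounded symplectic manifold is \emph{CH-rigid}, meaning that the Hofer norm induces a genuine metric on its Hamiltonian orbit \cite[Conjecture 1.2]{U14}.

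Both conjectures hold for Lagrangians \cite{Ch98,Ch00} and for hypersurfaces \cite{LM,U14}. In the Lagrangian case the capacity inequality itself needs some hypothesis \cite{DR}, although width bounds hold for large non-monotone classes \cite{BM,FL}. In intermediate codimension, positivity of the displacement energy is known for stable submanifolds \cite{Bo,Gi,Ke,U11} and when the characteristic foliation is a fibration \cite{Zi,U14}, under hypotheses on the ambient manifold. Every coisotropic submanifold is also rigid with respect to isotopies supported near a point \cite{U22}. The closest negative result of which we are aware is that of Ginzburg and G\"urel \cite{GG}. They used Hamiltonian plugs to remove the \emph{leafwise} intersections of a hypersurface with arbitrarily small energy, but the hypersurface itself remains rigid.

Codimension two is the first case beyond hypersurfaces, and six is the first dimension in which it differs from the Lagrangian case. Our first theorem says that both conjectures already fail there. Following Usher, a submanifold is \emph{weightless} if the induced pseudometric on its orbit is identically zero.

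\begin{thm}\label{T:energy}
Let $(W,\omega)$ have dimension $2n\ge 6$, and let $T\subset W$ be a closed connected symplectic submanifold of codimension four with trivial symplectic normal bundle. Then every neighbourhood of $T$ contains a closed connected coisotropic submanifold $C$ of codimension two that is weightless and satisfies
\[
d(C)=0.
\]
\end{thm}

This applies to $(S^2)^n$, to the standard torus $T^{2n}$, and to the product of any symplectic four-manifold with a closed symplectic manifold of positive dimension. It also applies to the one-point blow-up of any symplectic six-manifold, with $T$ a line in the exceptional divisor.

Our second theorem puts no condition on $W$. Let $e(C,V)$ be the infimal energy needed to move $C$ off a set $V$.

\begin{thm}\label{T:rigid}
Every symplectic manifold of dimension $2n\ge6$ contains a closed connected coisotropic submanifold $C$ of codimension two and an open set $V$ meeting $C$ such that $e(C,V)=0$. In particular, $C$ is not CH-rigid.
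\end{thm}

Taking products with circles gives the same conclusion in codimension $k$ for $2\le k\le n-1$. Thus, in each geometrically bounded symplectic $2n$-manifold, Usher's conjecture holds in codimension $k\geq1$ exactly when $k=1$ or $k=n$. Theorem \ref{T:rigid} also excludes, even in $\R^{2n}$, a coisotropic version of the other Lagrangian energy-capacity inequality \cite{HLS}, which bounds $e(L,V)$ from below by a relative capacity of $V$.

Both theorems are proved in Section \ref{S:proofs}. The key ingredient is a plug, built in Section \ref{S:plugs}, that opens a hole in the leaves passing through a bounded transverse region and leaves the neighbouring leaves unpunctured. A hole can be pushed around by a Hamiltonian supported near its transverse region. If the regions of two holes barely overlap, the commutator of two such pushes has small Hofer norm, by an estimate of Eliashberg and Polterovich \cite{EP}. Yet this commutator braids the holes, and so changes the holonomy along a loop that passes between them. The change is tiny, but a diffeomorphism preserving $C$ amplifies it until it moves $C$ off a fixed open set. This argument occupies Section \ref{S:disjoin} and uses no holomorphic curves.

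The submanifolds in Theorem \ref{T:energy} are non-orientable, and the ambient form is not exact. We do not know whether a closed coisotropic submanifold of codimension two in $\R^{2n}$ can have zero displacement energy. Remark \ref{R:euler} explains why our construction cannot produce one.

\section{The rigid locus and rotation charts}

\subsection{The rigid locus}

Hamiltonian diffeomorphisms are generated by compactly supported functions, $\phi_H$ is the time-one map of $H$, and $\|\cdot\|$ is the Hofer norm. For a closed submanifold $C\subset W$ of positive codimension, put
\[
e(C,V)=\inf\{\|\phi\| : \phi(C)\cap V=\emptyset\},\qquad d(C)=e(C,C).
\]
The Chekanov--Hofer pseudometric on the orbit of $C$ is
\[
\delta(C,C')=\inf\{\|\phi\|:\phi(C)=C'\}.
\]
The Hofer closure $\bar\Sigma_C$ of the stabilizer of $C$ is the group of all $\phi$ with $\delta(C,\phi(C))=0$. Usher's \emph{rigid locus} is $R_C=\bigcap_{\phi\in\bar\Sigma_C}\phi^{-1}(C)$.

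\begin{lem}[{\cite[Lemma 4.2]{U14}, \cite[Proposition 2.2]{U15}}]\label{L:usher}
If $R_C$ is empty, then $C$ is weightless. The flow of any compactly supported function vanishing on $R_C$ lies in $\bar\Sigma_C$, and hence preserves $R_C$.
\end{lem}

In particular, if $C$ is coisotropic, then $R_C$ is a union of characteristic leaves.

\begin{lem}\label{L:open}
If $V$ is open and $e(C,V)=0$, then $V\cap R_C=\emptyset$. If also $V\cap C\ne\emptyset$, then $C$ is not CH-rigid.
\end{lem}

\begin{proof}
Let $\psi$ be generated by a Hamiltonian supported in $V$, and suppose that $\phi(C)\cap V=\emptyset$. Then $\phi^{-1}\psi\phi$ preserves $C$ and is within $2\|\phi\|$ of $\psi$. Hence $\psi\in\bar\Sigma_C$. Every point of $V\cap C$ is moved off $C$ by some such $\psi$.
\end{proof}

\begin{lem}[cf.\ \cite{EP}]\label{L:comm}
If $\psi(\supp\Phi_2)\cap\supp\Phi_1=\emptyset$, then $\|\Phi_2^{-1}\Phi_1^{-1}\Phi_2\Phi_1\|\le4\|\psi\|$.
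\end{lem}

\begin{proof}
The map $\psi\Phi_2\psi^{-1}$ commutes with $\Phi_1$ and is within $2\|\psi\|$ of $\Phi_2$.
\end{proof}

\subsection{Graphs and rotation charts}

Let $B$ be a surface and $T$ a symplectic manifold. Points of $T^*B\times T$ are written $(q,p,z)$. Our conventions are $\dot q=\partial_pH$, $\dot p=-\partial_qH$, and $\frac{d}{dt}u(z)=\{u,H\}$, where the bracket is that of $T$.

Let $\nu$ be a closed $1$-form on $B$ and $h$ a function on $T$ with complete flow. Where $\nu=d\theta$, the time-one map of $-\theta h$ is
\begin{equation}\label{E:graph}
(q,p,z)\mapsto \bigl(q,\;p+h(z)\nu_q,\;\phi_h^{-\theta(q)}(z)\bigr).
\end{equation}
So the \emph{graph} $\{p=h(z)\nu_q\}$ is coisotropic of codimension two. Its leaves cover $B$, and its holonomy along a loop $\lambda$ is the flow of $h$ for time $-\int_\lambda\nu$. We may likewise take the graph of a sum $\sum h_i\nu_i$ when the $\nu_i$ have disjoint supports.

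Let $U=(-a,a)\times B^{2n-6}$ be the product of an interval and a round ball centred at $0$, with coordinates $\zeta=(y,z')$. Put
\[
U_0=\tfrac13U,\qquad U_1=\tfrac23U,\qquad U_*=\{\zeta\in\tfrac14U: y>a/8\}.
\]
Let $Z=\R/12\Z\times U$, with points $(x,\zeta)$ and bracket $\{u,w\}=u_xw_y-u_yw_x+\{u,w\}_{z'}$. We abbreviate $Z(x_0,x_1)=[x_0,x_1]\times\overline{U_1}$. From now on, $T$ is either $Z$ or a closed connected symplectic manifold containing $Z$ as an open subset.

\begin{defn}
Let $g$ be a symplectomorphism of $T$ that restricts to $Z$ as $(x,\zeta)\mapsto(x+\alpha,\zeta)$ with $\alpha$ irrational. For $\ell\ge100$, let $E$ be the quotient of
\[
\{|q_2|<50,\ |p|<5\}\subset T^*\R^2\times T
\]
by $(q_1+\ell,q_2,p,z)\sim(q_1,q_2,p,g(z))$. A \emph{rotation chart} for a coisotropic submanifold $C_0\subset W$ is an open symplectic embedding $E\subset W$ with $C_0\cap E=\{p=0\}$.
\end{defn}

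The numerical sizes are only a normalization. Suppose that in some symplectic chart $C_0$ is the graph of $H\nu$ over an annulus, that $\nu$ has period $1$, and that $\phi_H$ is an irrational rotation in $x$ on $Z$. Then \eqref{E:graph} gives a rotation chart once $\omega$ has been multiplied by a large constant and the coordinates $q,p,y,z'$ have been rescaled accordingly. This rescaling does not affect our conclusions.

Finally, we recall a standard operation. Suppose that two disjoint Lagrangian surfaces in a symplectic four-manifold are connected by an arc. Drag one along the arc by a Hamiltonian isotopy until it meets the other transversely and non-trivially, and resolve the double points by Lagrangian surgery \cite{Po}. The result is an embedded Lagrangian, obtained by replacing a small disk in each surface with one connected surface lying near the arc. We call this \emph{joining} the surfaces along the arc.

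\section{Coisotropic plugs}\label{S:plugs}

Let $\Pi=(-12,2)\times(-5,5)$, and let $D\subset\R^2$ be the closed unit disk. Fix an even function $\varrho\ge0$ supported in $(-\frac1{10},\frac1{10})$ with integral $1$. Let $\nu$ be the closed $1$-form on $\R^2\setminus D$ that equals $\varrho(q_2)\,dq_2$ for $q_1<0$ and vanishes for $q_1\ge0$. It counts crossings with the negative $q_1$-axis.

\begin{defn}\label{D:plug}
Let $h$ be a smooth function on $T$ supported in $Z(-4,0)$. A \emph{plug with flux $h$} is a properly embedded coisotropic submanifold $P\subset T^*\R^2\times T$ of codimension two with the following properties.
\begin{enumerate}
\item[(P0)] $P$ agrees with $\{p=0\}$ outside a compact subset of $\{q\in\Pi,\ |p|<3\}$. It is independent of $z$ for $z$ outside a compact subset of $Z$.
\item[(P1)] Every point of $P$ with $q_1\ge-3$, $q\notin D$ and $|p|\le\frac14$ satisfies $p=h(z)\nu_q$.
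\item[(P2)] For every $\eta>0$ there is a Hamiltonian diffeomorphism $\Psi$, generated in $\{|q|<1,\ |p|<\frac12\}$, such that every point of $\Psi(P)$ with $q\in D$ and $|p|\le\frac14$ has $p=0$ or $z\in Z(-4,\eta)$.
\end{enumerate}
\end{defn}

Thus, near $p=0$, the plug has a hole over $D$ with holonomy generated by $h$. The hole is absent when $x$ is slightly positive. This section is devoted to the following result.

\begin{thm}\label{T:plug}
Let $u_1,u_2,\dots$ be smooth functions with disjoint compact supports in $(-\frac12,0)\times U_0$. Assume that either
\begin{enumerate}
\item[(A)] $T$ is closed, or
\item[(B)] $T=Z$ and $|y|<\frac1{100}$ on $U$.
\end{enumerate}
There are $\bar\eps_j>0$ such that, whenever $0<\eps_j\le\bar\eps_j$ for all $j$, there is a plug $P$ whose flux equals $\sum_j\eps_ju_j$ on $Z(-1,0)$.

In case (A), there are moreover two disjoint compact Lagrangian disks $\Delta,\Delta'\subset T^*\Pi$ with the following property. Apart from a nowhere dense subset of $P$ contained in $(\Delta\cup\Delta')\times T$, every point of $P$ lies on a leaf that meets $\{q\notin\Pi\}$.
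\end{thm}

We first build a plug $P_0$ with zero flux, and then perturb it.

\subsection{Rotationally symmetric models}

Give $\R^2\times T$ coordinates $(s,\sigma,z)$, with $\sigma$ the momentum conjugate to $s$. Let $Y\subset\R^2\times T$ be a hypersurface that is invariant under $(s,\sigma)\mapsto(-s,-\sigma)$ and equals $\{\sigma=0\}$ near $\{0\}\times T$. Set
\[
\widehat Y=\{(s\mathbf e,\sigma\mathbf e,z):(s,\sigma,z)\in Y,\ \mathbf e\in S^1\}\subset T^*\R^2\times T .
\]
Near $q=p=0$ this is the zero section. Elsewhere it is cut out by the angular momentum $q_1p_2-q_2p_1$ and one rotation-invariant function. So $\widehat Y$ is coisotropic of codimension two. Its leaves are obtained by rotating the characteristics of $Y$.

Choose a smooth function $\tau\colon T\to[0,2]$, supported in $(-\frac32,\frac12)\times U_1$, such that $1$ is a regular value and
\[
(-\tfrac12,0)\times U_0\subset O:=\{\tau>1\},\qquad \{\tau\ge1\}\subset Z(-1,0).
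\]
Choose a smooth $b\colon\R\to[0,\frac14]$ that is positive exactly on $(\frac13,\frac23)$. We require that its only critical point there be a nondegenerate maximum $b(\frac12)=\frac14$.

Let $Q=[\frac14,\frac34]\times[0,1]$. Suppose that, for $z\in\supp\tau$, a hypersurface meets $Q$ in its top and bottom edges. To \emph{reconnect it in $Q$} is to replace these edges by
\begin{equation}\label{E:saddle}
\sigma(1-\sigma)=b(s)\,\tau(z).
\end{equation}
The result is smooth because $1$ is a regular value of $\tau$, and $\tau$ is constant along the characteristics of \eqref{E:saddle}. For fixed $\tau(z)=t$, the curve \eqref{E:saddle} is as follows.
\begin{itemize}
\item For $t<1$ it consists of two graphs $\sigma=\sigma_-(s,t)<\frac12$ and $\sigma=1-\sigma_-(s,t)$.
\item For $t=1$ it consists of two smooth arcs crossing at $(\frac12,\frac12)$.
\item For $t>1$ it consists of two U-shaped arcs. One joins the right-hand corners of $Q$, and the other joins the left-hand corners.
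\end{itemize}
Whenever we reconnect in a box, we make the symmetric change in its negative.

\subsubsection*{Model A}
Let $\gamma$ be a smooth convex closed curve in $\{0<s<1,\ 1\le\sigma\le2\}$ that contains the top edge of $Q$ and reaches $\sigma=2$. Let $Y$ be obtained from $(\{\sigma=0\}\cup\gamma\cup-\gamma)\times T$ by reconnecting in $Q$. For $z\notin\supp\tau$, the slice of $\widehat Y$ over $z$ is the zero section together with a disjoint Lagrangian torus.

Join these two surfaces along an arc from a point of the torus with $|p|=2$ to the point $q=(-4,3)$ of the zero section. Choose the arc in $\{q\in\Pi,\ q_1>-5,\ |p|<3\}$, with $|p|>1$ wherever $q_1\ge-\frac72$. The arc avoids the reconnection, so we can make the same modification for all $z$. Call the result $P^+$.

\subsubsection*{Model B}
Let $\gamma$ be a smooth convex closed curve in $\{|s|<1,\ 1\le\sigma\le2\}$ containing $[-\frac34,\frac34]\times\{1\}$. Choose a smooth compact convex body in $\{|s|<1,\ 1\le\sigma\le2\}\times U$ whose boundary is $\gamma\times\overline{U_1}$ over $\overline{U_1}$. Multiply this boundary by $\R/12\Z$, and apply the time-one map of $-2\chi(s)y$. Here $\chi=1$ for $s\le-\frac15$, $\chi=0$ for $s\ge\frac15$, and $|\chi'|\le5$.

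This gives a closed hypersurface $Y'\subset\{\frac34<\sigma<\frac94\}$. As a set it is unchanged for $|s|\ge\frac15$. However, a characteristic over $\overline{U_1}$ that has coordinates $(x,\zeta)$ where $s\ge\frac15$ now has coordinates $(x-2,\zeta)$ where $s\le-\frac15$.

Put $\tau'(x,\zeta)=\tau(x+2,\zeta)$. Its support lies in $Z(-4,-\frac32)$ and is disjoint from that of $\tau$. Reconnect $\{\sigma=0\}\cup Y'\cup-Y'$ in $Q$ using $\tau$, and in the mirror image $[-\frac34,-\frac14]\times[0,1]$ of $Q$ using $\tau'$. Since the supports are disjoint, these changes do not interfere. Call the result $Y$, and put $P^+=\widehat Y$.

\medskip
In either model, $P^+$ is the zero section near $\{q_1\le-5\}$. Let $P_0$ agree with $P^+$ over $\{q_1\ge-5\}$ and be invariant under the cotangent lift of the reflection $q_1\mapsto-10-q_1$. In Model A we put $\tau'=0$, and in both models we put
\[
\Omega=\{\tau>1\}\cup\{\tau'>1\}\cup\{|p|>\tfrac12\}.
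\]

\begin{lem}\label{L:flatten}
$P_0$ is a plug with flux $0$. Property (P2) persists under any modification of $P_0$ inside $\Omega$.
\end{lem}

\begin{proof}
Properties (P0) and (P1) hold by construction. Given $\eta$, choose $t_0<1$ with $\{\tau\ge t_0\}\subset Z(-4,\eta)$. Choose $t_1\in(t_0,1)$ and a function $\lambda\colon\R\to[0,1]$ with $\lambda(t)=1$ for $t\le t_0$ and $\lambda(t)=0$ for $t\ge t_1$.

Put $S(s,t)=-\int_s^\infty\sigma_-(s',t)\,ds'$. Let $\kappa$ be supported in $[0,\frac12)$ and equal to $1$ near $[0,\max\sigma_-(\cdot,t_1)]$. Define $\Psi$ as the time-one map of
\[
\lambda(\tau(z))\,S(|q|,\tau(z))\,\kappa(|p|).
\]
This function is smooth and compactly supported, and its flow preserves $\tau$. It replaces the lower graph $\sigma_-$ by $(1-\lambda)\sigma_-$ and moves nothing else in $P_0$. Since $\supp\tau'\subset Z(-4,0)$, this proves (P2).

Finally, $\Psi$ is the identity on $\Omega$, and points of $\Omega$ with $|p|\le\frac14$ have $z\in Z(-4,0)$.
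\end{proof}

\subsection{Adding flux}

The holonomy through a reconnection twists without bound as $\tau\to1$. We doubled $P^+$ in order to cancel this twisting. Let $\Xi=[-5,-\frac9{10}]\times[-\frac1{10},\frac1{10}]$ and $N=S^1\times[-\frac1{10},\frac1{10}]$.

\begin{lem}\label{L:annulus}
There is an embedding $\iota\colon N\times O\to P_0\cap\Omega$ with $\iota^*\omega=\omega_T$ and the following properties.
\begin{enumerate}
\item $N$ contains a copy of $\Xi$, with second coordinate $q_2$, on which $\iota(q,z)=(q,0,z)$.
\item In Model B, $N$ contains another copy of $\Xi$, with second coordinate $\pm q_2$, on which $\iota(q,z)=(q,0,\vartheta(z))$ for a symplectic embedding $\vartheta\colon O\to\{\tau'>1\}$.
\item The rest of the image lies in $\Omega'=\{|q|<1\}\cup\{q_1<-3\}\cup\{|p|>\frac12\}$.
\end{enumerate}
\end{lem}

\begin{proof}
We construct disjoint embedded strips in leaves of $P^+$, depending smoothly on $z\in O$. Each strip begins with $\Xi\times\{0\}\times\{z\}$ and ends perpendicularly on the line $q_1=-5$.

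In Model A, $P_0=\{(\xi,z):\xi\in L_{\tau(z)}\}$ for a family $L_t\subset T^*\R^2$ of Lagrangian surfaces. They are smooth, except for two circles in $L_1$. Locally $P_0$ is cut out by two functions of $(\xi,\tau(z))$. Away from the singular circles, its leaves therefore project by local diffeomorphisms to the $L_t$, with $z$ moving along the flow of $\tau$. In particular, paths in the smooth part of $L_t$ lift to leaves.

For $t>1$, choose a smooth family of strips in $L_t$ as follows. Start with $\Xi$, pass through the right-hand U-shaped arc, follow the torus to the joining region, descend to the zero section near $(-4,3)$, and end at $(-5,3)$. Lift these strips to the leaves.

In Model B, follow the characteristic of $Y$ that starts at $(5,0,z)$ in the direction of decreasing $s$. It passes through the right-hand U-shaped arc in $Q$ and runs over the top of $Y'$, where $x$ decreases by $2$. It thus reaches the other box with $\tau'>1$, passes through the left-hand U-shaped arc there, and arrives at a point $(-5,0,\vartheta(z))$. Lift it to $\widehat Y$ with $\mathbf e=(-1,0)$ initially, turning $\mathbf e$ to $(1,0)$ while on $Y'$. Both ends then run along the negative $q_1$-axis. Thicken this path to a strip by varying $\mathbf e$.

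In both models, glue each strip to its mirror image. The reflection acts trivially on $T$, so the ends match and we obtain $\iota$. The closed form $\iota^*\omega$ has $TN$ in its kernel, so it is pulled back from $O$. By (1) it equals $\omega_T$. The other assertions follow from the description of the strips.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:plug}]
By the coisotropic neighbourhood theorem \cite{Go}, $\iota$ extends to a symplectic embedding $\bar\iota$ of a neighbourhood of $N\times O$ in $T^*N\times O$. By the relative Moser argument, we may take $\bar\iota(q,p,z)=(q,p,z)$ over the first copy of $\Xi$, and $\bar\iota(q,p,z)=(q,p,\vartheta(z))$ over the second.

Let $\nu_N=\varrho(r)\,dr$, where $r$ is the second coordinate on $N$. Replace $\iota(N\times O)$ by the image under $\bar\iota$ of the graph of $\bigl(\sum_j\eps_ju_j\bigr)\nu_N$.

The $j$th term changes the inclusion of $P_0$ on a compact set, by an amount that tends to $0$ in $C^\infty$ with $\eps_j$. These compact sets are disjoint. If the $\bar\eps_j$ are small enough, the successive modifications therefore converge in $C^\infty$ to an embedding. Its image $P$ is coisotropic, since this condition is closed under $C^1$ limits.

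We may also arrange that all the modifications take place in $\Omega$, and that those away from the copies of $\Xi$ take place in $\Omega'$. Then (P0) and (P2) persist. Property (P1) holds with $h=\sum\eps_ju_j$ in Model A, and with $h=\sum\eps_j(u_j\pm u_j\circ\vartheta^{-1})$ in Model B. The extra terms are supported in $Z(-3,-2)$.

It remains to describe the leaves in case (A). Where $\tau\le1$, the modification changes neither the submanifold nor its tangent spaces.

For $t<1$, the surface $L_t$ is connected, because of the joining. For $t=1$, let $\Delta$ be the Lagrangian disk obtained by rotating the graph of $\sigma_-(\cdot,1)$ over $0\le s\le\frac12$. It is smooth up to its boundary, which is one of the singular circles. Let $\Delta'$ be its mirror image. Then $L_1\setminus(\Delta\cup\Delta')$ is smooth and connected.

For $t>1$, let $N_t\subset L_t$ be the annulus used in Lemma \ref{L:annulus}. Its core meets the circle $\{|q|=2,\ p=0\}$ once, transversely. Hence $L_t\setminus\operatorname{int}N_t$ is connected, and $P$ is unmodified over it. In the modified part, every point can be joined within its leaf to $\iota(\partial N\times O)$, since the leaves of a graph cover $N$.

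Lifting paths, we see that every point of $P$ outside $(\Delta\cup\Delta')\times\{\tau=1\}$ lies on a leaf that meets $\{q\notin\Pi\}$.
\end{proof}

\section{Disjunction with small energy}\label{S:disjoin}

Let $C_0\subset W$ be a closed coisotropic submanifold with a rotation chart $E$ whose fibre $T$ satisfies (A) or (B). We use the coordinates of the fundamental domain $|q_1|\le\ell/2$.

Put $\eta_j=10^{-j}$. Choose non-zero smooth functions $a_j$ supported in $(-2\eta_j,-\eta_j)$ and symmetric about $-\frac32\eta_j$. Choose $v\in C_c^\infty(U_0)$, even in $y$, with $v=y^2$ on $\frac14U$. Let $P$ be the plug given by Theorem \ref{T:plug} for
\[
u_j(x,\zeta)=a_j(x)v(\zeta),
\]
and let $h$ be its flux. We insert two copies of $P$ into $C_0$.
\begin{itemize}
\item The first is moved by a rigid motion of $\R^2$ so that $D$ becomes the unit disk $D_1$ about $(0,-10)$ and the negative $q_1$-axis points downward. It lies over $\Pi_1=(-5,5)\times(-22,-8)$.
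\item The second is translated so that $D$ becomes the unit disk $D_2$ about $(-10,10)$. It lies over $\Pi_2=(-22,-8)\times(5,15)$. To this copy we also apply $(x,y,z')\mapsto(-x,-y,z')$, which makes sense by (P0).
\end{itemize}
Call the resulting closed coisotropic submanifold $C$, and let $\nu_1,\nu_2$ be the two copies of $\nu$.

\begin{thm}\label{T:key}
If the $\eps_j$ decrease sufficiently fast, then $e(C,V)=0$ for an open set $V$ containing $\{q_2=0,\ p=0,\ \zeta\in U_*\}$. The disjoining Hamiltonians are supported in $E$.
\end{thm}

For each $j$ we shall disjoin $C$ from $V$ with energy $O(\eta_j)$. Fix $j$, and write $\eta=\eta_j$ and $\eps=\eps_j$. We assume that
\begin{equation}\label{E:tail}
\Bigl\|\sum_{i>j}\eps_iu_i\Bigr\|_{C^2}\le\eps^2 .
\end{equation}

\subsection{Positioning the holes}

The function $s\mapsto\int a_j'(x)a_j(x+s)\,dx$ has positive derivative at $0$. As $\alpha$ is irrational, we can choose $t\in\alpha\Z+12\Z$ with $3\eta<t<3.1\eta$ and
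\begin{equation}\label{E:overlap}
\int a_j'(x)\,a_j(x+t-3\eta)\,dx\ne0 .
\end{equation}

\begin{lem}\label{L:position}
There is a Hamiltonian diffeomorphism $\Gamma$, generated in $E\cap\{|q_2|>2\}$, such that $C^*=\Gamma(C)$ has the following form. Put
\begin{align*}
h_1&=h, & Z_1&=Z(-4,\eta),\\
h_2(x,y,z')&=h(-x-t,-y,z'), & Z_2&=Z(-5\eta,4).
\end{align*}
Consider points of $C^*\cap E$ with $q_1,q_2\ge-13$ and $|p|\le\frac14$. Those with $q\notin D_1\cup D_2$ satisfy $p=h_1\nu_1+h_2\nu_2$. Those with $q\in D_i$ have $p=0$ or $z\in Z_i$.
\end{lem}

\begin{proof}
Multiply $p_1$ by a compactly supported cut-off function of $q_2$, $|p|$ and, in case (B), $\zeta$. Choose it to be supported in $\{3<q_2<17\}$ and equal to $1$ near the compact set that carries the second plug.

The resulting flow preserves $\{p=0\}$ and translates the second plug in the $q_1$-direction. After time $\ell$ the plug is back over $\Pi_2$, with $x$ shifted by $\alpha$. A suitable positive or negative iterate shifts $x$ by $-t$. Now apply (P2) to both plugs, and use (P1).
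\end{proof}

On $Z(-1,0)$, the support of $h$ consists of the supports of the $u_i$ and points with $x=0$. Hence $h_1$ vanishes for $-10\eta\le x\le-2\eta$, and $h_2$ vanishes for $-\eta\le x\le6\eta$. Fix $\beta\in C_c^\infty(U)$ equal to $1$ near $\overline{U_1}$. Choose cut-off functions $\chi_i=\tilde\chi_i(x)\beta(\zeta)$, with values in $[0,1]$ and equal to $1$ near $Z_i$, such that
\[
\supp\tilde\chi_1\subset(-5,2\eta),\qquad \supp\tilde\chi_2\subset(-6\eta,5).
\]
Then \emph{near each point of $\supp h_1\cup\supp h_2$, each $\chi_i$ is identically $0$ or identically $1$}.

Set $h_i^*=\chi_1\chi_2h_i$. These functions retain exactly the terms with index at least $j$. By \eqref{E:tail} and the symmetry of $a_j$ and $v$, we have in $C^2$
\begin{equation}\label{E:uw}
h_1^*=\eps u+O(\eps^2),\qquad h_2^*=\eps w+O(\eps^2),
\end{equation}
where $u=u_j$ and $w=a_j(x+t-3\eta)v(\zeta)$.

\subsection{Braiding the holes}

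The following choices are independent of $j$. Consider the crossing strips
\[
S_1=(-2,2)\times(-12,22),\qquad S_2=(-12,12)\times(8,12).
\]
Let $X_1$ be a non-negative multiple of $\partial_{q_2}$, compactly supported in $S_1$, with coefficient non-increasing in $|q_1|$. We require that its time-one map $f_1$ translate a neighbourhood of $D_1$ by $(0,30)$. Let $X_2$ be a non-negative multiple of $\partial_{q_1}$, compactly supported in $S_2$, whose time-one map $f_2$ translates a neighbourhood of $D_2$ by $(20,0)$.

The disks $D_1$ and $f_1(D_1)$ miss $S_2$, while $D_2$ and $f_2(D_2)$ miss $S_1$. Therefore
\[
F=f_2^{-1}f_1^{-1}f_2f_1
\]
is the identity near $D_1\cup D_2$. Put $\nu_i'=F_*\nu_i$.

\begin{lem}\label{L:word}
On the band $\{|q_2|\le2\}$ we have $\nu_i'=d\theta_i$, where $\theta_i=0$ for $|q_1|\ge2$. On every horizontal line in the band,
\[
\int(\theta_1\,d\theta_2-\theta_2\,d\theta_1)=\pm2 .
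\]
\end{lem}

\begin{proof}
The form $\nu_1$ counts crossings with the ray $r_1$ going down from $D_1$, and $\nu_2$ counts crossings with the ray $r_2$ going left from $D_2$. The forms $\nu_i'$ vanish on the band for $|q_1|\geq2$. Let $\lambda$ be a horizontal segment in the band from $q_1=-3$ to $q_1=3$. Since $f_2(\lambda)=\lambda$, the crossings of $F^{-1}(\lambda)$ with $r_i$ correspond to those of $f_1(\lambda)$ with $r_i'=f_2f_1(r_i)$.

The curve $r_2'$ is the horizontal ray going left from $(9,10)$. The curve $r_1'$ descends from $(0,19)$ and lies in $\{q_1\ge0\}$. It follows $\{q_1=0\}$, except for a finger in $S_2$ that passes around the right of $f_2(D_2)$.

The curve $f_1(\lambda)$ ascends in $\{q_1<0\}$, passes above $f_1(D_1)$, and descends in $\{0<q_1\le3\}$. After cancelling consecutive opposite crossings, it therefore crosses $r_2'$ upward, $r_1'$ leftward, $r_2'$ downward and $r_1'$ rightward, in this order.

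In particular $\int_\lambda\nu_i'=0$, which gives the primitives $\theta_i$. Since $\nu_1\wedge\nu_2=0$, the stated integral depends only on this sequence of crossings. For this sequence, $(\theta_1,\theta_2)$ runs once around a unit square.
\end{proof}

Let $\kappa$ be supported in $[0,1)$ and equal to $1$ on $[0,\frac12]$. Let $\Phi_i$ be the time-one map of
\[
\chi_i(z)\,\kappa(|p|)\,\langle p,X_i(q)\rangle,
\]
and put $\Phi=\Phi_2^{-1}\Phi_1^{-1}\Phi_2\Phi_1$.

\begin{lem}\label{L:braid}
There are constants $A_0>0$ and $0<c\le\frac14$, independent of $j$, such that $\|\Phi\|\le A_0\eta$ and
\[
\Phi(C^*)\cap\{|q_2|\le2,\ |p|\le c\}\subset\{p=h_1^*\,d\theta_1+h_2^*\,d\theta_2\}.
\]
\end{lem}

\begin{proof}
Translation of $x$ by $8\eta$ moves $\supp\chi_2$ off $\supp\chi_1$. On $\supp\Phi_2$, this translation is generated by $8\eta y$ times a cut-off function of $(q,p,\zeta)$ that is independent of $j$. Lemma \ref{L:comm} gives the bound on $\|\Phi\|$.

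While $|p|\le\frac12$, the flow defining $\Phi_i$ moves $(q,p)$ by the cotangent lift of $\chi_i(z)X_i$, and
\[
\dot z=\langle p,X_i\rangle X_{\chi_i}.
\]
Thus $\log|p|$ changes at a rate bounded independently of $j$. Choose $c$ so small that a trajectory of the four successive flows that ends with $|p|\le c$ has $|p|\le\frac14$ throughout.

Let $\mathbf x=(q,p,z)\in C^*$, and suppose that $\Phi(\mathbf x)\in\{|q_2|\le2,\ |p|\le c\}$. If $q\notin S_1\cup S_2$, then $\mathbf x$ is fixed, and $p$ and both $d\theta_i$ vanish there. Otherwise Lemma \ref{L:position} applies to $\mathbf x$.

We cannot have $q\in D_1$ and $z\in Z_1$. Indeed, $\Phi_1$ would carry such a point to a point over $f_1(D_1)$, where $\Phi_2$ is the identity, and so $\Phi(\mathbf x)=\mathbf x$ would lie outside the band. Similarly, we cannot have $q\in D_2$ and $z\in Z_2$. Two cases remain.

\emph{Case 1: $z\notin\supp h_1\cup\supp h_2$.} Then $p=0$. The flows keep $p=0$ and fix $z$, and $h_1^*(z)=h_2^*(z)=0$, as required.

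\emph{Case 2: $z\in\supp h_1\cup\supp h_2$.} Both $\chi_i$ are constant near $z$, so the flows fix $z$. If one of them is $0$, then $\Phi(\mathbf x)=\mathbf x$ lies over the band, so $p=0$; also $h_i^*(z)=0$. If both are $1$, then $\Phi$ acts by the cotangent lift of $F$. As $F$ fixes $D_1\cup D_2$, we have $q\notin D_1\cup D_2$ and $p=h_1\nu_1+h_2\nu_2$. The image point therefore satisfies $p=h_1^*\nu_1'+h_2^*\nu_2'$.
\end{proof}

\subsection{Averaging and amplification}

Next we remove the oscillating part of $p_1$. What is left has size $\eps^2$ and does not vanish over $U_*$.

\begin{lem}\label{L:average}
There is $A>0$, depending on $j$ but not on the $\eps_i$, with the following property. If $\eps$ is sufficiently small and \eqref{E:tail} holds, then there is a Hamiltonian diffeomorphism $\Theta$ with $\|\Theta\|\le A\eps$ such that every point of $\Theta\Phi(C^*)$ with $|q_2|\le1$, $|p|\le c/4$ and $\zeta\in U_*$ satisfies
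\[
A^{-1}\eps^2\le|p_1|\le|p|\le A\eps^2 .
\]
\end{lem}

\begin{proof}
We take $\Theta=\phi_{K_2}\phi_{K_1}$, where $K_1$ and $K_2$ are functions of $(q,z)$ on the band, of $C^2$-size $O(\eps)$ in $z$. They are cut off by a fixed function of $(q_2,p)$ equal to $1$ near $\{|q_2|\le1,\ |p|\le c\}$. In this set the flows fix $q$ and change $p$ by $O(\eps)$. Trajectories ending at the points in the statement therefore stay in this set, and start on the graph in Lemma \ref{L:braid}.

Let $K_1=\theta_1h_1^*+\theta_2h_2^*$. A point of that graph has $p=d_qK_1(q,z_0)$. If $z_s$ denotes its trajectory in $T$, then after time one
\begin{align*}
p&=d_qK_1(q,z_0)-\int_0^1d_qK_1(q,z_s)\,ds\\
&=-\tfrac12\{d_qK_1,K_1\}+O(\eps^3)\\
&=\tfrac12\eps^2(\theta_1\,d\theta_2-\theta_2\,d\theta_1)\{u,w\}+O(\eps^3),
\end{align*}
by \eqref{E:uw}. The right-hand side may be evaluated at $z_1$, since $z$ has moved by $O(\eps)$. In particular $|p|=O(\eps^2)$, and $p_1=\eps^2f+O(\eps^3)$, where
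\[
f=\tfrac12(\theta_1\partial_{q_1}\theta_2-\theta_2\partial_{q_1}\theta_1)\{u,w\}
\]
is a smooth function on the band in $E$, independent of the $\eps_i$.

On each torus on which $q_2$, $p$ and $\zeta$ are constant, the flow $\varphi^s$ of $\partial_{q_1}$ is an irrational linear flow. Writing $\tilde a(x)=a_j(x+t-3\eta)$, we have
\[
\{u,w\}=(a_j'\tilde a-a_j\tilde a')\,v\,\partial_yv.
\]
By Lemma \ref{L:word}, the mean of $f$ over such a torus is therefore
\[
\bar f(\zeta)=\pm\frac1{6\ell}\Bigl(\int a_j'\tilde a\,dx\Bigr)v\,\partial_yv .
\]
By \eqref{E:overlap} and the choice of $v$, this does not vanish on $\overline{U_*}$.

The averages $f_S=\frac1S\int_0^Sf\circ\varphi^s\,ds$ converge uniformly to $\bar f$. Fix $S$ so that $f_S$ is bounded away from $0$ for $\zeta\in\overline{U_*}$, and set
\[
K_2=-\eps^2\int_0^S\Bigl(1-\frac sS\Bigr)f\circ\varphi^s\,ds .
\]
Integration by parts gives $\partial_{q_1}K_2=\eps^2(f-f_S)$. After the flow of $K_2$, we thus have $p_1=\eps^2f_S+O(\eps^3)$ and $|p|=O(\eps^2)$.
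\end{proof}

\begin{proof}[Proof of Theorem \ref{T:key}]
Choose a function $K(q_2,p_2)$, compactly supported in the rectangle $\{|q_2|<1,\ |p_2|<c/8\}$, such that $\phi_K^{-1}(0)$ does not lie on $\{p_2=0\}$. There are $c'>0$ and a neighbourhood $V'$ of $0$ in the rectangle with $\phi_K^{-1}(V')\subset\{|p_2|>c'\}$. Put
\[
V=\{(q_2,p_2)\in V',\ |p_1|<c/8,\ \zeta\in U_*\}.
\]
This set is independent of $j$.

The constants in Lemma \ref{L:average} do not depend on the amplitudes. We can therefore choose the $\eps_j\le\bar\eps_j$ inductively so that, for every $j$, condition \eqref{E:tail} holds, Lemma \ref{L:average} applies, $A\eps_j\le\eta_j$, and $A\eps_j^2<\min(c',c/8)$.

Fix $j$ again. Let $\psi(p_1)$ be supported in $\{0<|p_1|<c/8\}$ and equal to $1$ for $A^{-1}\eps^2\le|p_1|\le A\eps^2$. Put
\[
G=\beta(\zeta)\,\psi(p_1)\,K(q_2,p_2).
\]
Over the band, $C^*$ is $\{p=0\}$. So $\supp G$ misses $C^*$, and $\phi_G(C^*)=C^*$.

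We claim that $\phi_G\Theta\Phi(C^*)$ misses $V$. Where $\zeta\in U_*$, the flow of $G$ preserves $\zeta$ and $p_1$, and moves $(q_2,p_2)$ by the flow of $\psi(p_1)K$. So any $\mathbf x\in\Theta\Phi(C^*)$ with $\phi_G(\mathbf x)\in V$ has $\zeta\in U_*$, $|q_2|<1$ and $|p|\le c/4$. Lemma \ref{L:average} gives $\psi(p_1)=1$ and $|p_2|<c'$ at $\mathbf x$. But then its coordinates $(q_2,p_2)$ lie in $\phi_K^{-1}(V')$, a contradiction.

Finally, $\Gamma$ is the identity on $V$. Hence
\[
\Gamma^{-1}\phi_G\,(\Theta\Phi)\,\phi_G^{-1}\Gamma
\]
moves $C$ off $V$. It is conjugate to $\Theta\Phi$, so its Hofer norm is at most $(A_0+1)\eta_j$. This tends to $0$ as $j\to\infty$.
\end{proof}

\section{Proofs of Theorems \ref{T:energy} and \ref{T:rigid}}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{T:energy}]
The given neighbourhood of $T$ contains a symplectic product $B^4\times T$, where $B^4$ is a small ball.

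Using polar coordinates in a Darboux chart, embed a cylinder $Z$ in $T$, relatively compactly in a larger one. Choose $H_0\colon T\to\R$ equal to an irrational multiple of $y$ on $Z$. Let $Z_*=\R/12\Z\times U_*$. Any point of $T$ can be moved to any other by an autonomous Hamiltonian flow. By compactness, there are functions $H_1,\dots,H_k$ such that the sets $\phi_{H_i}(Z_*)$ cover $T$.

Join $k+1$ disjoint Lagrangian tori near the centre of $B^4$ to form a closed connected Lagrangian surface $B$. It contains disjoint two-sided circles $c_0,\dots,c_k$ with connected complement, one in each torus. It also contains a two-sided circle $\lambda$ that crosses $c_0$ once and misses the others. Let $\mu_i$ be a closed $1$-form that counts crossings with $c_i$, supported in a thin annulus about $c_i$.

For a large integer $m$, the graph
\[
C_0=\Bigl\{p=\frac1m\sum_{i=0}^kH_i(z)\,\mu_i\Bigr\}
\]
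lies in the product of $T$ with a Weinstein neighbourhood of $B$. It is a closed coisotropic submanifold. After rescaling $\omega$, it has a rotation chart over a neighbourhood of $\lambda$, with fibre $T$. Insert two plugs of type (A) to obtain $C$ and $V$ as in Theorem \ref{T:key}. By Lemma \ref{L:open}, $R_C\cap V=\emptyset$.

Let $C^\circ\subset C$ be the unmodified part lying over $B\setminus(\Pi_1\cup\Pi_2)$. It is a foliated $T$-bundle over a connected surface. Based at a point of $\lambda$ outside the supports of the $\mu_i$, its holonomy group contains every $\phi_{H_i}^{1/m}$, and hence every $\phi_{H_i}$. The fibre over this point meets $V$ in a set containing $Z_*$. So every leaf of $C^\circ$ meets $V$. As $R_C$ is a union of leaves, $R_C\cap C^\circ=\emptyset$.

By Theorem \ref{T:plug}, a dense set of points of $C$ lie on leaves that meet $C^\circ$, so $C$ is connected. The same theorem gives
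\[
R_C\subset(\Delta_1\cup\dots\cup\Delta_4)\times T
\]
for four disjoint compact Lagrangian disks $\Delta_i\subset T^*(\Pi_1\cup\Pi_2)$.

Suppose that $(\xi,z)\in R_C$ with $\xi\in\Delta_i$. Extend $\Delta_i$ to a slightly larger open Lagrangian disk $\Delta_i^+$, disjoint from the other disks. Choose a compactly supported vector field on $\Delta_i^+$ whose flow takes $\xi$ out of $\Delta_i$. It is the restriction of the Hamiltonian vector field of a function that is supported near $\Delta_i^+$ and vanishes on $\Delta_i^+$ and on the other disks. As a function on the chart, independent of $z$, this has compact support and vanishes on $R_C$. Its flow takes $(\xi,z)$ out of $R_C$, contradicting Lemma \ref{L:usher}.

Hence $R_C=\emptyset$, and $C$ is weightless. The projection of $C$ to $B^4$ is close to the centre, so $C$ is displaced by a cut-off translation of $B^4$. Its displaced image is at $\delta$-distance zero from $C$. Therefore $d(C)=0$.
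\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rigid}]
On $\C^{n-1}$ let $I_i=\pi|z_i|^2$ for $0\le i\le n-2$. Fix an irrational $\theta>0$, and put $H=\theta I_1+I_2+\dots+I_{n-2}$. Let
\[
C_0=\{I_0+H=1\}\times S^1\subset\C^{n-1}\times\C .
\]
Near $z_1=\dots=z_{n-2}=0$, use action-angle coordinates $(q_1,p_1)$ for $z_0$, with $p_1=I_0-1$ and $q_1\in\R/\Z$. Use coordinates $(q_2,p_2)$ along an arc of $S^1$ in which this arc is $\{p_2=0\}$. In these coordinates $C_0$ is the graph of $-H\,dq_1$.

The map $\phi_H$ rotates $z_1$ through an irrational angle and fixes the remaining coordinates. Polar coordinates for $z_1$ near a small circle therefore give a rotation chart with $T=Z$, after rescaling. Shrink $U$ so that (B) holds.

Theorem \ref{T:key} now gives $C\subset\C^n$ and an open set $V$ meeting $C$ with $e(C,V)=0$. The same holds for any component of $C$ that meets $V$. The submanifold and all the Hamiltonians lie in one bounded ball. After scaling, this ball embeds in any symplectic $2n$-manifold. Lemma \ref{L:open} shows that $C$ is not CH-rigid.
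\end{proof}

For codimension $k$ with $2\le k\le n-1$, take the example in $\C^{n-k+2}$ and multiply it by $(S^1)^{k-2}\subset\C^{k-2}$. Cutting off the Hamiltonians in the new variables, away from this torus, does not increase their norms.

\begin{rem}\label{R:euler}
The difference between the two theorems reflects a constraint on foliations by surfaces. Let $\mathbf e_C$ be the Euler class, twisted if necessary, of the characteristic foliation of a closed coisotropic submanifold $C$ of codimension two. Up to normalization, $\int_C\mathbf e_C\cup[\omega]^{n-2}$ is the mean Euler characteristic of the leaves.

This number vanishes if $\omega$ is exact. It also vanishes if $C$ is orientable and displaceable, because $\mathbf e_C$ is, up to sign, the Euler class of the normal bundle. In these cases, the handles that a plug adds to some leaves must be compensated elsewhere.

In Model B the compensation comes from the two inner U-shaped arcs, which close up to an open family of spherical leaves. That family contains closed Lagrangians, so by \cite{Ch98} any submanifold of $\R^{2n}$ containing this plug has positive displacement energy. Model A avoids spherical leaves by adding topology for every $z\in T$, which requires a closed transversal.
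\end{rem}

\end{document}
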